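# The Detection Threshold of Semirandom Graph Bisection

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the semirandom model of Feige and Kilian, a graph with a planted bisection is handed to a monotone adversary, who may add edges inside the two parts and remove edges between them. For exact recovery this adversary costs nothing. We ask what it costs at the weakest detectable signal, where the random model has the Kesten–Stigum threshold $\lambda=1$. We show that the threshold moves to an explicit constant $\lambda_*=1.2908\ldots$. For $\lambda>\lambda_*$, a variant of Boppana's eigenvalue bound detects the planted bisection against every adversary, in polynomial time and for every sufficiently large average degree $d$. For $\lambda<\lambda_*$ and $d$ at least polylogarithmic, an efficient adversary defeats all polynomials of degree $d^{\Omega(1)}$. Slightly below $\lambda_*$ exhaustive search still succeeds, so the adversary opens a gap between statistical and low-degree detection with only two communities. Finally, we prove unconditionally that for $\lambda\le 1+c$ and large $d$ no algorithm can find a partition correlated with the planted one. The constant $c>0$ does not depend on $d$.

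## 1 Introduction

A minimum bisection of a graph splits its vertices into two equal parts and cuts as few edges as possible. Finding one is NP-hard, so algorithms for the problem are usually compared on graphs that hide a good bisection.

In the *planted bisection model* $\mathcal G_n(p,q)$, or stochastic block model, the vertices $V=\{1,\dots,n\}$ receive independent uniform labels $\sigma_i\in\{\pm1\}$. Each pair becomes an edge independently, with probability $p$ if the labels agree and $q<p$ otherwise. In the *semirandom model* $\mathcal A(\mathcal G_n(p,q))$ of Feige and Kilian [8], a *monotone adversary* then sees the graph and the labels. It may add any edges between equal labels and remove any edges between different labels. We use the parameters

$$\rho=\frac{p+q}{2}\le\frac12,\qquad d=n\rho,\qquad \lambda=\frac{(p-q)\sqrt n}{2\sqrt{\rho(1-\rho)}} .$$

For $p=\alpha/n$ and $q=\beta/n$, the quantity $\lambda^2$ tends to the familiar ratio $(\alpha-\beta)^2/(2(\alpha+\beta))$. An event holds with high probability (w.h.p.) if its probability tends to $1$ as $n\to\infty$.

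When $\lambda$ is a large multiple of $\sqrt{\log n}$, Boppana's spectral algorithm [4] finds the planted bisection and certifies it. Schuster and Liśkiewicz [24] proved that the algorithm withstands the adversary and is equivalent to the semidefinite program (SDP) of [8]. Together with [10], this shows that at logarithmic degree it reaches the optimal threshold for exact recovery, with or without the adversary.

For constant $\lambda$ one asks for less. A test achieves *detection* if w.h.p. it answers "random" on the Erdős–Rényi graph $G(n,\rho)$ and answers "planted" on the model. An estimator $\hat x\in\{\pm1\}^n$ achieves *weak recovery* if $\mathbb E\langle\hat x,\sigma\rangle^2=\Omega(n^2)$. In the semirandom model these guarantees must hold against every adversary. Without an adversary, both tasks have the Kesten–Stigum threshold $\lambda=1$, and efficient algorithms attain it [17, 22, 23].

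Moitra, Perry and Wein [18] discovered that this threshold is not robust: for constant $d$, a monotone adversary can prevent weak recovery slightly above it. Their adversary acts only at vertices of degree two, so its effect decays exponentially in $d$. To our knowledge, the location of the semirandom threshold has remained open, and so has the question of whether it differs from $1$ when $d$ is large.

**Our Results.** We locate the threshold for efficient detection, with a lower bound in the framework of low-degree polynomials. It is an explicit constant

$$\lambda_*=1.2908\ldots,\qquad \lambda_*^2=1.666\ldots .$$

Above $\lambda_*$ we give a polynomial-time test that works against all adversaries, for every degree $d_0\le d\le n/2$ (Theorem 3.1). Like Boppana's algorithm, it minimizes a largest eigenvalue over diagonal corrections.

Below $\lambda_*$, and for every $d$ from polylogarithmic up to $n/2$, we construct a polynomial-time adversary whose output no polynomial of degree $d^{\Omega(1)}$ separates from $G(n,\rho)$ (Theorem 4.1).

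Both bounds come from one observation. The adversary cannot decrease the quadratic form of a vector whose signs agree with $\sigma$. At $\lambda_*$ the best such vector reaches the edge of the spectrum of a random graph. This vector vanishes on about $16\%$ of the vertices. By changing pairs that touch those vertices, the adversary can make it the top eigenvector, and so remove the outlying eigenvalue.

We add two information-theoretic results. Weak recovery is impossible for every algorithm when $\lambda\le1+c$, uniformly over all large degrees (Theorem 5.1). So the loss found in [18] persists as a constant factor, even in dense graphs. On the other hand, exhaustive search achieves detection strictly below $\lambda_*$ (Theorem 5.2). The semirandom model therefore has a range in which detection is possible but low-degree polynomials fail.

Theorem 4.1 is unconditional for polynomials, but it is only evidence of hardness for general algorithms; see [12, 13] for the scope of such evidence. We do not determine the exact threshold for weak recovery.

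**Related Works.** SDPs achieve weak recovery against a monotone adversary when $\lambda$ exceeds a sufficiently large constant [9, 16, 18]. Liu and Moitra [15] obtain nearly optimal error rates in that range. Montanari and Sen [20] computed the SDP value of a random graph of large degree, and comparing it with the planted cut gives semirandom detection for $\lambda>2$. The algorithms of [2, 7] reach $\lambda=1$ under arbitrary changes to a small linear number of edges. Our adversary changes about $n\sqrt d$ edges. For planted dense subgraphs, Brennan and Bresler [5] showed by reductions that a monotone adversary can move a computational threshold.

We borrow several ideas. The optimal sign-constrained vector is the solution of non-negative principal component analysis, analyzed by Montanari and Richard [19]. Hiding a structure inside the bulk of the spectrum is the quiet planting of Bandeira, Banks, Kunisky, Moore and Wein [1]. The low-degree method for block models is due to Hopkins and Steurer [11]. Polynomials indexed by trees, and their Gaussian limits, appear in [3, 14, 21]. The comparison of sparse graphs with Gaussian matrices follows [6, 20].

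Section 2 defines $\lambda_*$ and the polynomials used in both directions. Section 3 presents the test and Section 4 the adversary. Section 5 contains the information-theoretic results, and Section 6 lists open problems. The proofs are collected in Section 7.

## 2 The Threshold and Tree Features

Throughout, $\lambda$ is fixed and $d=d(n)\le n/2$. The letter $C$ denotes constants that are independent of $n$ and $d$ and may change from line to line. For a graph with adjacency matrix $A$, put

$$\chi_{ij}=\frac{A_{ij}-\rho}{\sqrt{\rho(1-\rho)}},\qquad M_{ij}=\frac{\chi_{ij}}{\sqrt n}\quad(i\neq j),\qquad M_{ii}=0 .$$

In the planted model $\mathbb E[\chi_{ij}\mid\sigma]=\lambda\sigma_i\sigma_j/\sqrt n$. The adversary can only increase the numbers $\sigma_i\sigma_j\chi_{ij}$.

Let $Z$ be standard normal, and write $x_\pm=\max(\pm x,0)$. Let $t_*$ solve

$$\sqrt{\mathbb E(t+Z)_+^2}=1+\sqrt{\Pr[Z>t]} .$$

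The solution is unique, since the left side increases and the right side decreases in $t$. Call the common value $N$ and define

$$m=\frac{\mathbb E(t_*+Z)_+}{N},\qquad b=\frac{\mathbb E\,Z(t_*+Z)_+}{N}=\frac{\Pr[Z\le t_*]}{N},\qquad \lambda_*=\frac{t_*}{m}.$$

Numerically $t_*\approx1.0101$, $N\approx1.3952$, $m\approx0.7826$ and $b\approx0.6048$. The defining equation and the identity $N^2=\mathbb E(t_*+Z)(t_*+Z)_+$ give

$$N=2-b,\qquad \Pr[Z>t_*]=(1-b)^2,\qquad \lambda_*m^2=t_*m=2-2b. \tag{1}$$

Take independent standard normal variables $g_\tau$, one for each isomorphism type $\tau$ of finite rooted tree. Let $\mathcal H$ be their $L^2$ space. A *feature* is a polynomial in finitely many $g_\tau$.

Suppose the root of a tree $\alpha$ has $k_\tau$ children whose subtree is $\tau$. Put $e_\alpha=\prod_\tau \mathrm{He}_{k_\tau}(g_\tau)/\sqrt{k_\tau!}$, where $\mathrm{He}_k$ is the $k$-th Hermite polynomial. The $e_\alpha$ form an orthonormal basis of $\mathcal H$. Define an isometry $S$ by $Se_\tau=g_\tau$. Its adjoint $S^*$ removes the root of a tree whose root has exactly one child, and annihilates all other basis vectors.

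The variables $Sf$ are jointly Gaussian. Hence for $\|f\|=1$ and any square-integrable function $P$,

$$S^*P(Sf)=\mathbb E[ZP(Z)]\,f. \tag{2}$$

The map $f\mapsto(t_*+Sf)_+/N$ sends the unit sphere of $\mathcal H$ to itself and contracts by the factor $1/N$. Let $v$ be its fixed point, and put $y=(t_*+Sv)_-$. Then $v,y\ge0$, $vy=0$ and $\mathbb Ev=m$. By (1) and (2),

$$S^*v=bv,\qquad S^*y=-(1-b)^2v. \tag{3}$$

**Lemma 2.1.** *There are features $\hat v,\hat y$, each the square of a polynomial and with $\|\hat v\|=1$, for which $\sum_{k\ge0}\big(\|S^{*k}(\hat v-v)\|+\|S^{*k}(\hat y-y)\|\big)$ is arbitrarily small.*

We now evaluate features at vertices. Let $\xi_{ij}=\xi_{ji}$ be independent of each other and of $\sigma$. They are either the variables $\chi_{ij}$ of a graph from $G(n,\rho)$, or standard normal, in which case we set $d=n$. In both cases they have mean $0$ and variance $1$, and

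$$\mathbb E|\xi_{ij}|^k\le k^k(n/d)^{(k-2)/2}\qquad(k\ge2). \tag{4}$$

Let $\tau^+$ be $\tau$ with a new root attached above the old one. We call it a *branch*. Put

$$g_\tau(i)=\big(|\mathrm{Aut}\,\tau|\;n^{|E(\tau^+)|}\big)^{-1/2}\sum_\varphi\ \prod_{uw\in E(\tau^+)}\sigma_{\varphi(u)}\sigma_{\varphi(w)}\,\xi_{\varphi(u)\varphi(w)},$$

where $\varphi$ runs over the injective maps from $\tau^+$ to $V$ that send the root to $i$. For a feature $f$, let $f(i)$ be its value at $g_\tau=g_\tau(i)$. In particular $\hat v(i)\ge0$ and $\hat y(i)\ge0$.

An *island* $Q$ is a connected graph on a subset of $V$, together with a list of features placed at its vertices. It must have at least one edge or one feature. Put

$$X_Q=\prod_{e\in E(Q)}\sqrt n\,\xi_e\ \prod_{f\text{ placed at }i}\sigma_if(i).$$

A vertex of $Q$ is *odd* if its degree plus the number of features placed at it is odd.

**Lemma 2.2.** *Fix a finite set of features.*

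*(a) Let $Q_1,\dots,Q_r$ be vertex-disjoint islands with $h$ features and $o$ odd vertices in total. The joint cumulant of $X_{Q_1},\dots,X_{Q_r}$ vanishes if the islands have more than $Ch$ edges in total. Otherwise its absolute value is at most $(Ch)^{Ch}\,n^{1-r}d^{-o/4}$.*

*(b) Let $Q$ be a path with $k\ge0$ edges, carrying $f$ at one end, $f'$ at the other, and no further features. Then*

$$\mathbb EX_Q=\sum_{a=0}^k\langle S^{*a}f,\ S^{*(k-a)}f'\rangle+O(d^{-1/2}).$$

## 3 A Spectral Test in the Adversarial Model

Boppana's bound allows an arbitrary diagonal correction. We charge for the correction:

$$T_B(G)=\inf_{c\in\mathbb R^n_{\ge0}}\Big(\lambda_{\max}\big(M-\operatorname{diag}(c)\big)_++\frac{B^2}{n}\sum_ic_i\Big).$$

By the minimax theorem this is the value of an SDP,

$$T_B(G)=\max\Big\{\tfrac1n\langle M,X\rangle:\ X\succeq0,\ \operatorname{tr}X\le n,\ X_{ii}\le B^2\Big\}. \tag{5}$$

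> **Algorithm 1** (Detection).
> *Input:* a graph $G$. *Parameters:* $B$ and $\eta$.
> 1. Compute $T_B(G)$ to within $\eta/2$.
> 2. Output "planted" if the result exceeds $2+2\eta$, and "random" otherwise.

**Theorem 3.1.** *For every $\lambda>\lambda_*$ there are $B,\eta,d_0$ such that, for all $d_0\le d\le n/2$, Algorithm 1 achieves detection in $\mathcal A(\mathcal G_n(p,q))$ in polynomial time.*

The proof uses two lemmas. Let $M^g$ have zero diagonal and entries $\lambda\sigma_i\sigma_j/n+\xi_{ij}/\sqrt n$, with standard normal $\xi_{ij}$.

**Lemma 3.2.** *Fix $\sigma$, $\lambda\ge0$ and $L$. Let $nF(M)$ be the maximum of at most $e^{Ln}$ affine functions of $M$ whose linear coefficients are bounded by $L$. For a graph from $\mathcal G_n(p,q)$ with labels $\sigma$, w.h.p.*

$$|F(M)-\mathbb EF(M^g)|\le Cd^{-1/6}+o(1).$$

**Lemma 3.3.** *For all $\lambda,\eta>0$ there are $d_0$ and a finite set $\Sigma\subset[0,\infty)$ with the following property. If $d\ge d_0$, then w.h.p. there is $x\in\Sigma^n$ with $\sum_i x_i^2\le n$ and $\sum_i x_i\le0.79n$ such that the vector $w=(\sigma_ix_i)_i$ satisfies*

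$$\langle w,Mw\rangle\ge\big(2+(\lambda-\lambda_*)m^2-\eta\big)n$$

*in every graph that the adversary can produce.*

## 4 The Limitations of Low-Degree Tests

Write $\mathbb E_0$ for expectation under $G(n,\rho)$.

**Theorem 4.1.** *For every $\lambda<\lambda_*$ there are $\gamma>0$ and $C$ such that the following holds for $(\log n)^C\le d\le n/2$. There is a polynomial-time monotone adversary whose output $G$ satisfies*

$$|\mathbb Ef(G)|\le C\sqrt{\mathbb E_0f^2}$$

*for every polynomial $f$ of degree at most $d^\gamma$ in the entries of the adjacency matrix.*

Apply this to $f-\mathbb E_0f$. The means of $f$ under the two distributions then differ by at most $C$ standard deviations, so no such polynomial strongly separates them.

To describe the adversary, let $\xi$ come from an auxiliary graph drawn from $G(n,\rho)$. Let the $U_{ij}$ be independent and uniform on $[0,1]$, and put $\delta=d^{-1/4}$. For numbers $0\le K_{ij}\le d^{1/4}$, let $G[K]$ contain the pair $ij$ if and only if

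$$U_{ij}\le\rho+\sqrt{\rho(1-\rho)}\,\Big((1-\delta)\xi_{ij}+\frac{\sigma_i\sigma_jK_{ij}}{\sqrt n}\Big). \tag{6}$$

The right side lies in $[0,1]$. For the constant choice $K=\lambda$, the graph $G[\lambda]$ has law $\mathcal G_n(p,q)$. Increasing $K$ is a monotone change.

Fix $\lambda'\ge\lambda$ with $\lambda_*-\frac12<\lambda'<\lambda_*$.

> **Algorithm 2** (The adversary).
> *Input:* labels $\sigma$ and a graph $G_0$ from $\mathcal G_n(p,q)$.
> 1. Sample $(\xi,U)$ conditionally on $G[\lambda]=G_0$. This is done independently for each pair.
> 2. Compute $K_{ij}=\lambda'+\hat v(i)\hat y(j)+\hat y(i)\hat v(j)$.
> 3. Output $G[\min(K,d^{1/4})]$.

Since $K_{ij}\ge\lambda$, this adversary is monotone for large $d$. The next lemma chooses its features. Put $(f_1,f_2,f_3)=(1,\hat v,\hat y)$ and $R_z=\sum_{k\ge0}z^kS^{*k}$, and let

$$\Lambda=\begin{pmatrix}\lambda'&0&0\\0&0&1\\0&1&0\end{pmatrix},\qquad \Gamma(z)_{ab}=\langle R_zf_a,R_zf_b\rangle ,$$

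where the inner product is extended bilinearly to complex $z$. Thus $K_{ij}=\sum_{a,b}\Lambda_{ab}f_a(i)f_b(j)$.

**Lemma 4.2.** *The features in Lemma 2.1 can be chosen so that $\det(I-z\Lambda\Gamma(z))\ne0$ for all complex $z$ with $|z|\le1$.*

Without an adversary the corresponding determinant is $1-\lambda z$. Lemma 4.2 is therefore the Kesten–Stigum condition for the modified graph. It makes the expected signed count of a subgraph decay exponentially along long paths.

For a graph $H$ without isolated vertices, we use the following counts:

- $c(H)$ is the number of components that are cycles;
- $a(H)$ is the number of components that are trees;
- $l(H)$ is the number of leaves;
- $s(H)$ is the sum of the degrees of all vertices whose degree is not $2$.

Put $X_{ij}=(1-\delta)\sqrt n\,\xi_{ij}+\sigma_i\sigma_jK_{ij}$.

**Lemma 4.3.** *There are $\theta<1$ and $C$ such that, for all large $d$, all $2\le D\le n^{1/C}$ and all graphs $H$ on a subset of $V$ with $k\le D$ edges,*

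$$\Big|\mathbb E\prod_{e\in E(H)}X_e\Big|\le2\,C^{c(H)}\,\theta^k\,D^{Cs(H)}\,n^{-a(H)/2}\,d^{-l(H)/4}.$$

## 5 Algorithms with Unbounded Running Time

**Theorem 5.1.** *There are absolute constants $c>0$ and $d_0$ such that the following holds for $\lambda\le1+c$ and $d_0\le d\le n/2$. There is a monotone adversary against which every estimator $\hat x\in\{\pm1\}^n$ satisfies $\mathbb E\langle\hat x,\sigma\rangle^2=o(n^2)$.*

This covers constant and growing degrees alike. The adversary improves those vertices whose edges point most strongly to the wrong side.

**Theorem 5.2.** *There are absolute constants $c'>0$ and $d_0$ such that, for $\lambda\ge\lambda_*-c'$ and $d_0\le d\le n/2$, a test running in time $2^{O(n)}$ achieves detection in $\mathcal A(\mathcal G_n(p,q))$.*

The test exploits the fact that the vector of Lemma 3.3 has a smaller $\ell_1$ norm than a Gaussian vector of the same length.

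**Corollary 5.3.** *For $\lambda_*-c'\le\lambda<\lambda_*$ and $(\log n)^C\le d\le n/2$, detection in the semirandom model is possible. Yet against the adversary of Algorithm 2, no polynomial of degree $d^\gamma$ strongly separates the two hypotheses.*

## 6 Discussion and Open Problems

The plain spectral method works down to $\lambda=1$ on random graphs of large degree. Our results show that a constant factor of this performance depends on the exact distribution of the input. They also show that the robust part is obtained by an eigenvalue method close to Boppana's.

Three questions remain.

1. Is efficient weak recovery possible for all $\lambda>\lambda_*$? Our test finds a direction with a large quadratic form, but the adversary might keep that direction uncorrelated with $\sigma$.
2. Where are the information-theoretic thresholds? The constants $c$ and $c'$ that our proofs give are small.
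3. Does Theorem 4.1 extend to large constant $d$? There the polynomial features would have to be replaced by bounded ones.

## 7 Proofs

### Proof of Lemma 2.1

Let $\psi(x)=(t_*+x)_+/N$ and $\psi_-(x)=(t_*+x)_-$. Polynomials are dense in $L^4$ of the Gaussian measure. Approximating $\sqrt\psi$ and $\sqrt{\psi_-}$ gives squares of polynomials $P,P_-$ that are arbitrarily close to $\psi,\psi_-$ in $L^2$. We may normalize so that $\mathbb EP(Z)^2=1$.

Put $v_0=1$ and $v_{r+1}=P(Sv_r)$. Take $\hat v=v_r$ and $\hat y=P_-(Sv_r)$ for a large $r$. Each $v_r$ is a feature of norm $1$, and

$$\|v_{r+1}-v\|\le\|P-\psi\|+\|v_r-v\|/N .$$

Hence $\hat v\to v$ and $\hat y\to y$ in $\mathcal H$ as $r$ grows and the approximations improve.

By (2), $S^*v_{r+1}=b'v_r$, where $b'=\mathbb E\,ZP(Z)$ is close to $b<0.7$. Also $S^*v_0=0$, and $S^*\hat y$ is a bounded multiple of $\hat v$. So $\|S^{*k}\hat v\|$ and $\|S^{*k}\hat y\|$ are at most $C\cdot0.7^k$, uniformly. Dominated convergence finishes the proof. ∎

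### Proof of Lemma 2.2

(a) Expand the features into products of branches, and each branch into its embeddings. By multilinearity we get a sum of joint cumulants of $r$ monomials in the independent variables $\xi_e$ and $\sigma_i$. The *multiplicity* of a pair $e$ is the total exponent of $\xi_e$. Let $W$ be the graph formed by the islands and the images of all branches. A term vanishes unless all of the following hold:

1. Every edge of $W$ has multiplicity at least $2$.
2. Every $\sigma_i$ has even total exponent.
3. $W$ is connected. Otherwise the monomials split into two independent groups.

The branches have at most $Ch$ edges in total, and by condition 1 they cover all island edges. This proves the first claim. It also shows that there are at most $(Ch)^{Ch}$ *patterns*, that is, ways to choose the branches and to identify their vertices with each other and with island vertices.

Fix a pattern. Suppose $W$ has $F$ vertices and $E$ edges outside the islands, and let $x$ be the sum of (multiplicity $-\,2$) over all edges of $W$. The pattern has at most $n^F$ embeddings. Each island edge carries a factor $n^{1/2}$ and each branch edge a factor $n^{-1/2}$, and these multiply to $n^{-E-x/2}$. Write the cumulant as a sum of products of moments. By (4) it is at most $(Ch)^{Ch}(n/d)^{x/2}$. So the pattern contributes at most

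$$(Ch)^{Ch}\,n^{F-E}\,d^{-x/2}. \tag{7}$$

Contracting each island to a point leaves a connected graph, so $E\ge F+r-1$.

Now let $i$ be an odd vertex. The exponent of $\sigma_i$ is the number of features at $i$ plus the number of branch edges at $i$. By condition 2, the multiplicities of the edges of $W$ at $i$ have an odd sum. So one of these edges has multiplicity at least $3$. Hence $x\ge o/2$, which proves (a).

(b) By (7), only patterns with $E=F$ and $x=0$ matter, up to an error $O(d^{-1/2})$. In these patterns $W$ is a tree, all multiplicities are $2$, and the signs $\sigma_i$ cancel.

Consider two branches of the same monomial of $f$. If their first edges differ, they share only their root. If their first edges agree, no third branch can use that edge, so the two branches coincide. Such a pair has total weight $1+O(1/n)$ if the branches are isomorphic, and cannot occur otherwise.

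Summing over the coinciding pairs is therefore Wick's formula, which expands a monomial in the $g_\tau$ in the basis $e_\alpha$. Here $\alpha$ is the tree formed by the unpaired branches. So we may assume that $f$ and $f'$ are single injectively embedded trees $\alpha$ and $\alpha'$, with $\alpha$ normalized by $(|\mathrm{Aut}\,\alpha|\,n^{|E(\alpha)|})^{-1/2}$ and likewise $\alpha'$.

Each edge of the path is covered by exactly one of the two trees, and each other edge of $W$ by both. Thus $\alpha$ covers the first $a$ edges of the path and $\alpha'$ the remaining $k-a$, for some $a$. All other edges form a tree $\tau$ hanging from the meeting point. This is possible exactly when $S^{*a}e_\alpha=S^{*(k-a)}e_{\alpha'}=e_\tau$. In that case $\alpha$, $\alpha'$ and $\tau$ have equally many automorphisms, and the total weight is $1+O(1/n)$. Summing over $a$ gives (b). ∎

### Proof of Lemma 3.2

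Let $A_1,A_2,\dots$ be the affine functions, and put $F_\beta=(\beta n)^{-1}\log\sum_j e^{\beta A_j(M)}$. Then $|F_\beta-F|\le L/\beta$. The second and third derivatives of $F_\beta$ in one entry are $O(\beta/n)$ and $O(\beta^2/n)$.

Corresponding entries of $M$ and $M^g$ have equal means. Their variances differ by $O(1/(n\sqrt d))$, and their centered third absolute moments are $O(1/(n\sqrt d))$. Replacing the entries one at a time and using Taylor's formula gives

$$|\mathbb EF_\beta(M)-\mathbb EF_\beta(M^g)|=O\big((\beta+\beta^2)/\sqrt d\big).$$

Take $\beta=d^{1/6}$. Finally, $F$ is $O(1/n)$-Lipschitz in each entry, so the Efron–Stein inequality gives $\operatorname{Var}F(M)=O(1/n)$. ∎

### Proof of Lemma 3.3

For $x\ge0$ the adversary cannot decrease $\langle w,Mw\rangle$. By Lemma 3.2 it is therefore enough to bound from below the expected maximum of $\langle w,M^gw\rangle/n$ over the admissible $x$. This expectation does not depend on $\sigma$.

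Start with $x_i=\hat v(i)$, evaluated on the Gaussian variables $\xi$ of $M^g$. Apply Lemma 2.2 to single vertices carrying the features $\hat v,1$ or $\hat v,\hat v$. Distinct vertices have covariance $O(1/n)$, so $\frac1n\sum_i x_i\to\mathbb E\hat v$ and $\frac1n\sum_i x_i^2\to1$ in probability. Applying the lemma also to a single edge gives

$$\tfrac1n\mathbb E\langle w,M^gw\rangle\ \longrightarrow\ 2\langle\hat v,S^*\hat v\rangle+\lambda(\mathbb E\hat v)^2 .$$

By Lemma 2.1, (3) and (1), the limit can be made arbitrarily close to $2b+\lambda m^2=2+(\lambda-\lambda_*)m^2$.

Now replace $x_i$ by $(1-\eta')\min(x_i,B)$, rounded down to a multiple of $\eta'$. Both $\mathbb Ex_i^4$ and $\mathbb E\|M^g\|^4$ are bounded. So for large $B$ and small $\eta'$ the expectation changes arbitrarily little. Since $m<0.79$, the new vector is admissible w.h.p. The exceptional event contributes $o(1)$. ∎

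### Proof of Theorem 3.1

Put $\eta=(\lambda-\lambda_*)m^2/4$. Take $\Sigma$ from Lemma 3.3, and let $B=\max(1,\max\Sigma)$. The matrix $ww^T$ is feasible in (5). So w.h.p. $T_B(G)\ge2+3\eta$ for every graph the adversary can produce.

Now let $G$ be drawn from $G(n,\rho)$, and fix $\eta'>0$. Choose a map $\pi$ from $\mathbb R$ to a finite set, with $|\pi(x)|\le|x|$, such that $\mathbb E(\zeta-\pi(\zeta))^2\le\eta'^2$ for every centered normal $\zeta$ of variance at most $B^2$.

For $X$ feasible in (5), draw $\zeta\sim\mathcal N(0,X)$ and put $w_i=\pi(\zeta_i)$. Write $\|M\|_{\infty\to1}=\max_{x,x'\in\{\pm1\}^n}\langle x,Mx'\rangle$. Grothendieck's inequality, whose constant is less than $2$, gives

$$\langle M,X\rangle\le\mathbb E\langle w,Mw\rangle+4\eta'B\|M\|_{\infty\to1}\le2n+\max_{w\in\pi(\mathbb R)^n}\langle w,(M-2I)w\rangle+4\eta'B\|M\|_{\infty\to1}.$$

For $\lambda=0$ we have $\mathbb E(\|M^g\|-2)_+\to0$. By Lemma 3.2, for large $d$ the maximum is at most $\eta'n$ and $\|M\|_{\infty\to1}\le3n$, w.h.p. Thus $T_B(G)\le2+13\eta'B$, which is at most $2+\eta$ for small $\eta'$. ∎

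### Proof of Lemma 4.2

We first use $(1,v,y)$ in place of $(f_1,f_2,f_3)$. Put

$$\mu=\mathbb Ey=Nm-t_*,\qquad \nu=\mathbb Ey^2=1+t_*^2-N^2,\qquad\omega=(1-b)^2,\qquad\beta=\frac1{1-bz}.$$

By (3), $R_z1=1$, $R_zv=\beta v$ and $R_zy=y-z\omega\beta v$. Since $\langle v,y\rangle=0$,

$$\Gamma(z)=\begin{pmatrix}1&\beta m&\mu-z\omega\beta m\\ \beta m&\beta^2&-z\omega\beta^2\\ \mu-z\omega\beta m&-z\omega\beta^2&\nu+z^2\omega^2\beta^2\end{pmatrix}.$$

Let $\kappa=\lambda_*(1-m^2)\approx0.5003$, $\kappa'=\lambda'(1-m^2)$ and $\varepsilon=\lambda_*-\lambda'$. Expanding the determinant gives

$$\det(I-z\Lambda\Gamma(z))=(1-\kappa'z)\big(1+z^2\beta^2(2\omega-\nu)\big)-\lambda'z(m+z\beta\mu)^2 .$$

Comparing coefficients with the help of (1) gives

$$m(1-bz)+z\mu=m(1-\kappa z),\qquad(1-bz)^2+z^2(2\omega-\nu)=(1-z)^2+\lambda_*m^2z(1-\kappa z).$$

Since $\lambda_*\kappa'=\lambda'\kappa$, we obtain

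$$(1-bz)^2\det(I-z\Lambda\Gamma(z))=(1-z)^2(1-\kappa'z)+\varepsilon m^2z(1-\kappa z). \tag{8}$$

The right side is positive on $[0,1]$. On $[-1,0]$ it is at least $1-2\varepsilon>0$. A non-real root would satisfy

$$z+\frac1z-2=-\varepsilon m^2+\varepsilon m^2(\kappa-\kappa')\frac{z}{1-\kappa'z}.$$

For $|z|\le1$ and $\operatorname{Im}z>0$, the imaginary part is at most $0$ on the left and positive on the right. The case $\operatorname{Im}z<0$ follows by conjugation. So (8) has no root in the closed unit disc.

By Lemma 2.1, the matrix $\Gamma(z)$ of $(1,\hat v,\hat y)$ approximates that of $(1,v,y)$ uniformly on this disc. ∎

### Proof of Lemma 4.3

Write $s=s(H)$, and call a vertex *special* if its degree in $H$ is not $2$.

*Expansion.* In each factor $X_{ij}$, choose either the term $(1-\delta)\sqrt n\,\xi_{ij}$ or one of the terms $\Lambda_{ab}\,\sigma_if_a(i)\,\sigma_jf_b(j)$. In the first case call the edge *kept*, and in the second case *cut*. A cut edge places one feature at each of its ends.

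The components of the graph of kept edges on $V(H)$ are vertex-disjoint islands. Their odd vertices are exactly the vertices of odd degree in $H$. Now expand $\mathbb E\prod_QX_Q$ as a sum, over the partitions of the islands into blocks, of products of joint cumulants.

In each resulting term, let $t$ be the number of islands that lie in blocks of size at least $2$. *Mark* these islands, and also all islands containing a special vertex. The *marking* of the term consists of the marked islands, their features and their partition into blocks.

*Tree components.* Consider a tree component of $H$. If it has no cut edge, it is an island without features, and $\mathbb EX_Q=0$. Otherwise it contains an island with exactly one feature. Then $X_Q$ changes sign under $\sigma\mapsto-\sigma$, and again $\mathbb EX_Q=0$. So in a nonzero term every tree component has an island in a block of size at least $2$. Hence $t\ge a(H)$.

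*Marked islands.* There are at most $s+t$ marked islands. An island is connected, so it carries at most $2+\sum_{i\in Q}(\deg_Hi-2)$ features. The marked islands therefore carry at most $3(s+t)$ features in total.

By Lemma 2.2(a), in a nonzero term they have at most $C(s+t)$ edges. So there are at most $D^{C(s+t)}$ relevant markings for each $t$. All leaves of $H$ lie in marked islands. Hence the same lemma bounds the product of the cumulants of the marked blocks by

$$D^{C(s+t)}\,n^{-t/2}\,d^{-l(H)/4}. \tag{9}$$

*Unmarked islands.* Fix a marking. The edges of $H$ that are not kept edges of marked islands form two kinds of pieces. Some are whole cycle components of $H$. The others are at most $3(s+t)$ *gaps*. A gap is a path, possibly closed, whose first and last edges are cut and attached to marked islands, and whose inner vertices are unmarked. The choices on different pieces can be made independently.

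An unmarked island is a block by itself. It is either a whole cycle, with expectation $0$, or a path with one feature at each end. Let $\Gamma_{n,j}$ be the $3\times3$ matrix of the expectations $\mathbb EX_Q$ for paths with $j$ edges, and put

$$\Gamma_n(z)=\sum_j(1-\delta)^jz^j\,\Gamma_{n,j}.$$

By Lemma 2.2, this is a polynomial of bounded degree that converges to $\Gamma(z)$ as $d\to\infty$.

Put $\Pi(z)=z\Lambda\Gamma_n(z)$. The sum over all choices on a gap with $j$ edges is an entry of the coefficient of $z^j$ in

$$(I-\Pi(z))^{-1}z\Lambda .$$

The sum over all choices on an unmarked cycle of length $j$ is the coefficient of $z^j$ in

$$\operatorname{tr}\big(z\Pi'(z)(I-\Pi(z))^{-1}\big).$$

Here the derivative counts the possible positions of a fixed edge within the stretch formed by a cut edge and the island that follows it.

By Lemma 4.2 there is $\theta<1$ such that both functions are analytic and uniformly bounded on $|z|\le1/\theta$ for large $d$. By Cauchy's estimate both sums are at most $C\theta^j$ in absolute value.

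*Conclusion.* The gaps and the unmarked cycles contain all but $C(s+t)$ edges of $H$. Together with (9), this gives

$$\Big|\mathbb E\prod_eX_e\Big|\le C^{c(H)}\theta^kd^{-l(H)/4}\sum_{t\ge a(H)}D^{C(s+t)}n^{-t/2}.$$

The series has ratio at most $1/2$, and $a(H)\le s$. The lemma follows. ∎

### Proof of Theorem 4.1

Let $D=\lfloor d^\gamma\rfloor$. The products $\chi_H=\prod_{e\in E(H)}\chi_e$ are orthonormal under $G(n,\rho)$. By the Cauchy–Schwarz inequality it suffices to show that

$$\sum_{|E(H)|\le D}(\mathbb E\chi_H)^2\le C .$$

*Removing the truncation.* By (6), $\mathbb E\chi_H$ equals $n^{-|E(H)|/2}\,\mathbb E\prod_eX_e$ with $K$ replaced by $\min(K,d^{1/4})$. Lemma 2.2(a) for a single vertex gives $\mathbb Ef_a(i)^{2j}\le(Cj)^{Cj}$. By Markov's inequality, some $K_{ij}$ exceeds $d^{1/4}$ with probability at most $2n\exp(-d^{\gamma_1})$, for a constant $\gamma_1>0$.

We always have $|X_e|\le n^C$, and there are at most $n^{2D}$ graphs $H$. So the truncation changes the sum by at most $n^{CD}\exp(-d^{\gamma_1})$. This is $o(1)$ if $\gamma\le\gamma_1/2$ and $d$ is at least a sufficiently large power of $\log n$.

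*Summing over $H$.* The bound of Lemma 4.3 is multiplicative over components, apart from the factor $2$. There are at most $n^j$ cycles of length $j$. So the cycle components contribute a factor of at most

$$\exp\Big(C^2\sum_j\theta^{2j}\Big)=O(1).$$

Now let $H$ have $k$ edges and no cycle component, and put $s=s(H)$. It consists of at most $s$ special vertices joined by $s/2$ paths. So for each $s$ there are at most $D^{Cs}$ isomorphism types.

Let $g=k-|V(H)|+a(H)$, which is nonnegative. Each type has at most $n^{|V(H)|}$ copies, so it contributes at most $4D^{Cs}n^{-g}d^{-l(H)/2}$. Counting degrees gives

$$\sum_{\deg i\ge3}(\deg i-2)=l(H)+2\big(k-|V(H)|\big)\le l(H)+2g .$$

Hence $s\le4l(H)+6g$, and so $n^{-g}d^{-l(H)/2}\le d^{-s/8}$. The total is at most $4\sum_{s\ge0}D^{Cs}d^{-s/8}$, which is bounded when $\gamma$ is small. ∎

### Proof of Theorem 5.1

It suffices to treat a single value $\lambda=1+c$, because the adversary can first increase $\lambda$ to it.

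*The adversary.* Orient the pairs of $V$ so that the adjacency matrix of the resulting tournament is within $o(n)$, in operator norm, of the matrix with all entries $1/2$. A random orientation has this property. *Row* $i$ consists of the pairs oriented away from $i$. Put

$$s_i=\sqrt{2/n}\sum_{j\in\text{row }i}\sigma_i\sigma_j\chi_{ij}.$$

Fix a smooth, nondecreasing, nonconstant function $u:\mathbb R\to[0,1]$ whose derivative is supported in $[-4,-3]$, and a small $\varepsilon>0$. Given $\sigma$, the rows are independent. Reweight the law of row $i$ by $1+\varepsilon u(s_i)$ and normalize.

The weight increases under monotone changes. By Harris' inequality the new law stochastically dominates the old one, and by Strassen's coupling theorem a monotone adversary can produce it. Relative to $G(n,\rho)$, the new row has likelihood ratio

$$L_i^\sigma\ \propto\ \big(1+\varepsilon u(s_i)\big)\prod_{j\in\text{row }i}\Big(1+\frac{\lambda\sigma_i\sigma_j\chi_{ij}}{\sqrt n}\Big).$$

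Its fourth moment is bounded.

*A Gaussian calculation.* Let $a=\lambda/\sqrt2$, and let $\ell(x)\propto e^{ax}(1+\varepsilon u(x))$ be normalized by $\mathbb E\ell(Z)=1$. Put $\Psi(r)=\mathbb E\,\ell(Z)\ell(Z')$, where $Z,Z'$ are standard normal with correlation $r$. Define

$$\Theta(r)=\frac{1+r}2\log\frac{\Psi(r)}{1+r}+\frac{1-r}2\log\frac{\Psi(-r)}{1-r}.$$

We claim that $\varepsilon$ and $\lambda>1$ can be chosen so that

$$\Theta''(0)<0\qquad\text{and}\qquad\Theta(r)<0\quad\text{for }0<|r|\le1. \tag{10}$$

Put $m_j=\mathbb E\,Z^j\ell(Z)$. The Hermite expansion of $\ell$ gives $\Psi(r)=1+m_1^2r+\frac12(m_2-1)^2r^2+\cdots$.

For $\varepsilon=0$ we have $\Psi(r)=e^{a^2r}$. Since $\Psi^{(j)}(r)=\mathbb E\,\ell^{(j)}(Z)\ell^{(j)}(Z')$, the first four derivatives of $\log\Psi$ differ from those of $a^2r$ by $O(\varepsilon)$, uniformly for $|r|\le1$ and $a\le1$. Also

$$\tfrac{1+r}2\log(1+r)+\tfrac{1-r}2\log(1-r)\ge \tfrac{r^2}2+\tfrac{r^4}{12}.$$

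As $\Theta$ is even, Taylor's formula yields

$$\Theta(r)\le\tfrac12\big((m_2-1)^2-(1-m_1^2)^2\big)r^2+\big(C\varepsilon-\tfrac1{12}\big)r^4 .$$

At $\varepsilon=0$ and $\lambda=1$, both $m_2-1$ and $1-m_1^2$ equal $1/2$. Near this point the coefficient of $r^2$ is therefore negative if and only if $m_2+m_1^2<2$. Let $x=a+Z$. Gaussian integration by parts gives

$$\frac{\partial}{\partial\varepsilon}\big(m_2+m_1^2\big)\Big|_{\varepsilon=0}=\operatorname{Cov}\big(u(x),\,x^2+2ax\big)=\mathbb E\,u'(x)(x+3a)<0,$$

because $3a<3$. Fix a small $\varepsilon>0$, and then take $\lambda>1$ close enough to $1$. This proves (10).

*The second moment.* We may condition on $|\sum_i\sigma_i|\le n^{2/3}$, which holds w.h.p. By passing to subsequences, we may assume that $d$ either tends to infinity or converges.

Let $\sigma,\sigma'$ be two such labelings, with overlap $r=\langle\sigma,\sigma'\rangle/n$. By the choice of the orientation, in all but $o(n)$ rows each of the four values of $(\sigma_j,\sigma_j')$ occurs half as often as in $V$, up to $o(n)$. The error terms are uniform in $\sigma,\sigma'$.

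Suppose first that $d\to\infty$. In those rows, the central limit theorem and the bound on fourth moments give

$$\mathbb E_0L_i^\sigma L_i^{\sigma'}=\Psi(\sigma_i\sigma_i'r)+o(1).$$

Each remaining row contributes a bounded factor. Put $L^\sigma=\prod_iL_i^\sigma$, and sum over the possible overlaps using Stirling's formula. By (10), for every $\eta>0$ there is $\gamma>0$ such that, for large $n$,

$$\mathbb E_{\sigma,\sigma'}\big[\mathbf 1_{|r|\ge\eta}\,\mathbb E_0L^\sigma L^{\sigma'}\big]\le\exp\Big(n\max_{|r|\ge\eta}\Theta(r)+o(n)\Big)\le e^{-2\gamma n}. \tag{11}$$

Suppose next that $d$ converges to a finite limit, which we again call $d$. A typical row then has a Poisson number $k$ of edges, with mean $d/2$. The signs $(\sigma_i\sigma_j,\sigma_i'\sigma_j')$ of these edges become independent pairs $(x_j,x'_j)$ of uniform signs with correlation $\sigma_i\sigma_i'r$. The ratio $L_i^\sigma$ tends to

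$$\ell_k(x)\ \propto\ \Big(1+\varepsilon u\big(\sqrt{2/d}\,\textstyle\sum_jx_j\big)\Big)\prod_{j\le k}\big(1+\lambda x_j/\sqrt d\big).$$

Let $c_k=\mathbb E_x\ell_k(x)$, which lies in $[\frac12,2]$. Change the reference law by reweighting each row of $G(n,\rho)$ by $c_k$. From now on, in this case, $\mathbb E_0$ and $L^\sigma$ refer to the new law. The previous computation then applies with $\Psi$ replaced by

$$\Psi_d(r)=\mathbb E\big[\ell_k(x)\ell_k(x')/c_k\big],$$

where $x_j,x_j'$ have correlation $r$.

We have $\Psi_d(0)=1$, and Fourier expansion shows that $\Psi_d$ is a power series with nonnegative coefficients. As $d\to\infty$, the central limit theorem gives $c_k\to1$ in probability and $\Psi_d\to\Psi$ pointwise on $[-1,1]$. Because the coefficients are nonnegative, they then converge in $\ell_1$. So the convergence is uniform on $[-1,1]$, and it holds for all derivatives near $0$. Hence (10) and (11) remain true for $d\ge d_0$.

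*Conclusion.* Put $L=\mathbb E_\sigma L^\sigma$. Let $\sigma,\sigma'$ now be two independent samples from the posterior given $G$. Distinguishing whether $L\le e^{-\gamma n}$, we get from (11)

$$\Pr[|r|\ge\eta]=\mathbb E_0\Big[\frac{\mathbb E_{\sigma,\sigma'}\mathbf 1_{|r|\ge\eta}L^\sigma L^{\sigma'}}{L}\Big]\le e^{-\gamma n}+e^{\gamma n}e^{-2\gamma n}.$$

So $\mathbb Er^2\to0$. For any estimator, the Cauchy–Schwarz inequality gives

$$\mathbb E\langle\hat x,\sigma\rangle^2\le n\,\mathbb E\big\|\mathbb E[\sigma\sigma^T\mid G]\big\|_F\le n^2\sqrt{\mathbb Er^2}=o(n^2).\qquad∎$$

### Proof of Theorem 5.2

Let $\Omega=\{w\in\mathbb R^n:\|w\|_2^2\le n,\ \|w\|_1\le0.79n\}$. We first show that, for $\lambda=0$ and an absolute constant $c_0>0$,

$$\tfrac1n\mathbb E\max_{w\in\Omega}\langle w,M^gw\rangle\le2-c_0+o(1). \tag{12}$$

Vectors with $\|w\|_2^2\le0.99n$ give at most $0.99\|M^g\|$, which tends to $1.98$. Every other vector can be scaled up to one with $\|w\|_2^2=n$ and $\|w\|_1\le0.795n$. On this set, the Sudakov–Fernique inequality bounds the expected maximum of $\langle w,M^gw\rangle$ by $2\,\mathbb E\max_w\langle g,w\rangle+o(n)$, where $g$ is a standard normal vector. Moreover,

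$$2\langle g,w\rangle=\|g\|_2^2+n-\|g-w\|_2^2\le\|g\|_2^2+n-\tfrac1n\big(\|g\|_1-0.795n\big)_+^2 .$$

Since $\|g\|_1/n\to\sqrt{2/\pi}>0.797$, this proves (12). Bounding the maximum of the two cases costs only $o(1)$, by Gaussian concentration.

Put $c'=c_0/4$. We may assume $\lambda=\lambda_*-c'$, because a larger $\lambda$ is itself a monotone modification. Take $\Sigma$ from Lemma 3.3 with $\eta=c_0/4$. The test computes the maximum of $\langle w,Mw\rangle/n$ over $w\in\Omega\cap(\Sigma\cup-\Sigma)^n$ by exhaustive search.

In the semirandom model this maximum is at least $2-c_0/2$ w.h.p., by Lemma 3.3. On $G(n,\rho)$ with large $d$ it is at most $2-3c_0/4$ w.h.p., by (12) and Lemma 3.2. ∎
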